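\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
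\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{Justification of the Point Vortex Model by Smooth Solutions\\ of the Generalized Surface Quasi-Geostrophic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every collision-free trajectory of the generalized surface quasi-geostrophic (gSQG) point vortex model is a limit of smooth, compactly supported solutions of the inviscid gSQG equation. The result covers the whole family $0<\alpha<2$, including SQG, with intensities of any sign and any smooth monotone core profiles. No assumption is made on the lifespan of the solutions. If the cores have radius $\ep$, the solutions remain smooth and the cores remain nearly circular up to time $\ep^{-K}$, for every $K$, unless two vortices nearly collide. For intensities of one sign this never happens. The conclusions persist when the cores are perturbed by a sufficiently high power of $\ep$. We also construct global smooth solutions which follow self-similarly expanding configurations. The main tool is an adiabatic invariant, conserved to all orders, for the internal oscillations of the cores.
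\end{abstract}

\section{Introduction}
\subsection{Generalized Surface Quasi-Geostrophic Equation}
For $\alpha\in(0,2)$, the inviscid \emph{generalized surface quasi-geostrophic (gSQG) equation} on $\R^2$ is
\begin{equation}\label{eq:gSQG}
\p_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(G*\theta),\qquad G(x)=\frac{\Gamma(\frac\alpha2)}{2^{2-\alpha}\pi\Gamma(1-\frac\alpha2)}\,|x|^{-\alpha},
\end{equation}
where $\nabla^\perp=(-\p_2,\p_1)$. The case $\alpha=1$ is the SQG equation of geophysical fluid dynamics \cite{CMT}, and the limit $\alpha\to0^+$ is the 2D Euler equation. For $\alpha>1$, the velocity is less regular than the scalar it transports.

By a \emph{classical solution} we mean a $C^\infty$ solution whose support is bounded on compact time intervals. Classical solutions exist locally in time \cite{CMT,CCW,CCCGW}. In contrast with the Euler equation, the conservation laws give no control on their lifespan. Smooth solutions which live for a long time have instead come from special constructions. These include rotating solutions \cite{CCG}, traveling solutions \cite{GS}, and solutions asymptotic to an unstable radial vortex \cite{CFMS}.

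\subsection{Point Vortex Model}
Given intensities $a_1,\ldots,a_N\in\R\setminus\{0\}$, the \emph{gSQG point vortex model} is the system
\begin{equation}\label{eq:PVM}
\dot x_i=F_i^0(x)\coloneqq\sum_{j\neq i}a_j\nabla^\perp G(x_i-x_j),\qquad i\in\{1,\ldots,N\}.
\end{equation}
It is defined as long as $d(x)\coloneqq\min_{i\ne j}|x_i-x_j|$ is positive. Formally, it describes the solution $\sum_ia_i\delta_{x_i(t)}$ of \eqref{eq:gSQG}. The \emph{desingularization problem} asks for regular solutions $\theta_\ep$, made of $N$ cores of radius $\sim\ep$, which converge to this measure as $\ep\to0^+$.

For the Euler equation, Marchioro and Pulvirenti \cite{MP} proved convergence for general concentrated data. D\'avila, del Pino, Musso, and Wei \cite{DDMW} constructed smooth solutions along any collision-free trajectory, with a precise description of the cores. Concentration is known to persist for times $\sim|\log\ep|$ for general data \cite{BM}. For nearly circular cores which remain separated, Meyer \cite{Meyer} reached times $\sim\ep^{-1}|\log\ep|^{-1/2}$.

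For gSQG, convergence for general concentrated data was studied in the range $\alpha<1$ by Geldhauser and Romito \cite{GR}, Rosenzweig \cite{Ros}, and Cavallaro, Garra, and Marchioro \cite{CGM}. These works do not produce regular solutions of the inviscid equation. Indeed, the theorem of \cite{Ros}, which concerns classical solutions, has as a hypothesis that the lifespan of $\theta_\ep$ contains a fixed interval $[0,T]$. This is a serious hypothesis. A core turns over in time $\ep^{2+\alpha}$, which is also the lifespan provided by the local theory. One must therefore propagate regularity through $\ep^{-2-\alpha}$ turnovers, during which each core is strained by the others. The difficulty disappears for configurations which translate or rotate rigidly, since the problem is then elliptic. Many such configurations have been desingularized; see Ao, D\'avila, del Pino, Musso, and Wei \cite{ADDMW} and also \cite{GGS,CQZZ}. To our knowledge, classical solutions along a general trajectory of \eqref{eq:PVM} have not been constructed for any $\alpha\in(0,2)$.

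\subsection{Main Results}
We write $B_r$ for the closed disk of radius $r$ centered at the origin. A \emph{profile} is a smooth, radial, radially nonincreasing function on $\R^2$ with support in $B_1$ and integral $1$. Throughout the paper, we fix $\alpha\in(0,2)$, $N\geq2$, intensities $a_1,\ldots,a_N\in\R\setminus\{0\}$, and profiles $\Theta_1,\ldots,\Theta_N$.

\begin{thm}[Smooth vortex dynamics]\label{thm:main}
Let $x_1^0,\ldots,x_N^0\in\R^2$ be pairwise distinct. There is a family of initial data $\theta_\ep^0\in C_c^\infty(\R^2)$ with the following property. Let $K>0$ and $\gamma\in(0,1)$. For all sufficiently small $\ep$, the classical solution of \eqref{eq:gSQG} with datum $\theta_\ep^0$ exists on an interval $[0,T_\ep]$ and has the form
\begin{equation}\label{eq:form}
\theta_\ep(t,x)=\sum_{i=1}^N\frac{a_i}{\ep^2}\,\omega_i^\ep\Big(t,\frac{x-x_i^\ep(t)}{\ep}\Big),\qquad \supp\omega_i^\ep(t)\subset B_4,\quad\int\omega_i^\ep\,dy=1,\quad\int y\,\omega_i^\ep\,dy=0.
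\end{equation}
Set $\delta(t)\coloneqq\min\{1,d(x^\ep(t))\}$. Then the following hold, with constants independent of $\ep$ and of $t\in[0,T_\ep]$.
\begin{enumerate}[(i)]
\item Either $T_\ep=\ep^{-K}$ or $\delta(T_\ep)\leq\ep^\gamma$.
\item For every integer $s\geq4$,
\[
\|\omega_i^\ep(t)-\Theta_i\|_{H^s}\leq C_s\big(\ep/\delta(t)\big)^{2+\alpha}.
\]
\item The centers satisfy $|x^\ep(0)-x^0|\leq C\ep^{3+\alpha}$ and
\[
|\dot x^\ep(t)-F^0(x^\ep(t))|\leq C\ep^2\delta(t)^{-3-\alpha}.
\]
\end{enumerate}
Moreover, there is an exponent $M=M(K)$ such that the same conclusions, with $s=4$, hold uniformly for all data $\theta_\ep^0+\sum_i\varphi_i$, where
\begin{equation}\label{eq:pert}
\varphi_i\in C^\infty_c(\R^2),\qquad\supp\varphi_i\subset x_i^0+B_{2\ep},\qquad\int\varphi_i\,dx=0,\qquad\|\varphi_i\|_{H^4}\leq\ep^M.
\end{equation}
\end{thm}

The second alternative in (i) can be excluded in the two cases of main interest.

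\begin{cor}\label{cor:main}
The solutions of Theorem \ref{thm:main} have the following properties for small $\ep$.
\begin{enumerate}[(a)]
\item Suppose that the solution $x(t)$ of \eqref{eq:PVM} with datum $x^0$ has no collision on $[0,T]$. Then $T_\ep\geq T$ and $|x^\ep(t)-x(t)|\leq C_T\ep^2$ on $[0,T]$. In particular, $\theta_\ep(t)$ converges weak-* to $\sum_ia_i\delta_{x_i(t)}$, uniformly on $[0,T]$.
\item Suppose that the intensities have the same sign. Then $T_\ep=\ep^{-K}$, and $\delta(t)$ is bounded below on $[0,\ep^{-K}]$ by a positive constant independent of $\ep$.
\end{enumerate}
\end{cor}

Part (a) solves the desingularization problem for the entire inviscid gSQG family. Part (b) concerns the intensities considered in \cite{Ros}. For these, the lifespan exceeds every power of $1/\ep$, for every initial configuration and however chaotic the motion. The centers need not follow one trajectory of \eqref{eq:PVM} for so long. By (iii), however, they are $O(\ep^2)$-close to some trajectory on each time window of fixed length.

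When the vortices move apart, the same estimates give global solutions. We identify $\R^2$ with $\mathbb{C}$.

\begin{thm}[Global expanding solutions]\label{thm:global}
Suppose that $x_i(t)=t^{\frac1{2+\alpha}+\ii\lambda}\xi_i$ solves \eqref{eq:PVM} for $t>0$, where $\lambda\in\R$ and the $\xi_i$ are pairwise distinct. Let $0<r<\frac1{2+\alpha}$. Then \eqref{eq:gSQG} has a classical solution $\theta$ on an interval $[T_0,\infty)$ such that $\supp\theta(t)\subset\bigcup_i(x_i(t)+B_4)$ and, for every $s$,
\[
\Big\|\theta(t)-\sum_{i=1}^Na_i\Theta_i(\cdot-x_i(t))\Big\|_{H^s}\leq C_s\,t^{-r},\qquad t\geq T_0.
\]
\end{thm}

Such trajectories exist for every $\alpha$, already with $N=3$ (see Remark \ref{rem:triangle}). Hence the SQG equation has global smooth solutions whose support has diameter $\sim t^{1/3}$. For the Euler equation, where global regularity is not an issue, expanding triples were desingularized by Zbarsky \cite{Zb} and by D\'avila, del Pino, Musso, and Parmeshwar \cite{DDMP}.

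\begin{remark}
Our data are prepared. Each core of $\theta_\ep^0$ is an area-preserving deformation of its profile, adapted to the strain of the other vortices, and the perturbations \eqref{eq:pert} are small. We make no claim about cores of arbitrary shape. By the scaling argument of \cite[Remark 1.3]{Ros}, a uniform lifespan for arbitrary cores would imply global regularity for all nonnegative data in $C_c^\infty$. We have not tried to optimize $M$, and we do not treat dissipation.
\end{remark}

\begin{remark}
No nondegeneracy condition is imposed on the profiles. They may have plateaus, and they need not solve a semilinear elliptic equation.
\end{remark}

\subsection{Outline of the Proof}
After rescaling, the cores have unit size and sit at points $z_1,\ldots,z_N$ at large mutual distance $d$. Their internal motion has frequencies $\gtrsim1$, while the configuration changes on the time scale $d^{2+\alpha}$.

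We first construct a family of states, parametrized by $z$, which is invariant under \eqref{eq:gSQG} up to an error smaller than every power of $1/d$. We look for these states as area-preserving deformations of the profiles. The radial part of the stream function is then free, and the only solvability conditions come from translations. They determine the velocity of $z$. High-order expansions for strained cores are familiar from the viscous theory of Gallay \cite{Gal} and Dolce and Gallay \cite{DG}.

With so small an error, we can afford to lose any fixed power of $t$ in the linear estimates. We cannot afford exponential growth, even at a rate $d^{-n}$. In suitable coordinates, the essential part of the linearized equation is
\[
\p_tq=\sJ\sA(z(t))q,
\]
where $\sJ$ is skew-adjoint and $\sA$ is self-adjoint. At $d=\infty$, the form $\jp{\sA q,q}$ is Arnold's energy for a monotone vortex \cite{Arn,GSv}, which is positive modulo translations. It is not conserved, because $z$ moves. Its positivity does, however, separate the positive frequencies of $\sJ\sA$ from the rest of the spectrum. Adapting Nenciu's superadiabatic projections \cite{Nen}, we construct an approximate projection $\sP(z)$ onto positive frequencies which commutes with the evolution to all orders. The quantity
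\[
\cN=\jp{\ii\sJ^{-1}\sP q,\sP q}
\]
is then conserved to all orders. It is coercive modulo translations, whatever the signs of the intensities. The translations are removed by modulating $z$, as in the theory of solitary waves \cite{Wei}. For this reason, instabilities of \eqref{eq:PVM} never enter the estimates.

The invariant $\cN$ controls only a weak norm, with a weight that vanishes wherever the profile is flat. We deal with the weight by splitting off a passively transported part of the perturbation, which is quadratically small. To recover regularity, we use a Sobolev norm in which each angular derivative carries a factor of $t$. The shear inside a core changes this norm at rate $O(1/t)$. The nonlocal term has order $\alpha-1$, but a commutator estimate in the spirit of \cite{CCCGW} shows that it contributes only at lower order. It is therefore controlled by interpolation with the weak norm.

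The proofs in \cite{GR,Ros,CGM} rest on the moment of inertia and on bounds for the kernel in absolute value, and these bounds restrict $\alpha$. Here the singularity of $G$ is handled through local integrability and the smoothing property of $G*$, which hold for all $\alpha<2$.

\subsection{Organization of the Paper}
Section \ref{sec:pre} contains notation and preliminary estimates. In Section \ref{sec:app}, we construct the approximate solutions, and in Section \ref{sec:ad}, the adiabatic invariant. Section \ref{sec:boot} combines them in a bootstrap argument. The main results are deduced in Section \ref{sec:pf}.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
We set
\[
\nu\coloneqq2+\alpha,\qquad\sigma\coloneqq1-\frac\alpha2\in(0,1).
\]
All constants may depend on $\alpha$, the intensities, and the profiles. We write $y^\perp=(-y_2,y_1)$ and
\[
\{f,g\}\coloneqq\nabla^\perp f\cdot\nabla g,\qquad\cR\coloneqq y^\perp\cdot\nabla .
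\]
Thus $\cR$ is the angular derivative, and \eqref{eq:gSQG} reads $\p_t\theta+\{G*\theta,\theta\}=0$. The bracket is invariant under diffeomorphisms with Jacobian $1$. The integral $\int f\{g,h\}$ is invariant under cyclic permutations when one of the functions has compact support. We denote by $\Pi g$ the function $g$ minus its average over circles centered at the origin.

\subsection{Symbols}
Let $Z\coloneqq\{z\in\R^{2N}:d(z)>d_0\}$, where $d_0\geq20$ will be increased finitely many times. We often write $d$ for $d(z)$. The indices $\mu,\mu'$ run over the $2N$ coordinates of $z$, and $\p_\mu$ is the corresponding derivative.

For a Fr\'echet space $E$, let $S^{-m}(E)$ be the set of smooth maps $g:Z\to E$ such that $d^{m+|\beta|}\p_z^\beta g$ is bounded in $E$ for each multi-index $\beta$. We put $S^{-\infty}=\bigcap_mS^{-m}$, and we omit $E$ when it is finite-dimensional or a space of smooth functions on a compact set. Orders add under continuous bilinear maps. We use two further standard facts.

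First, let $\mathcal F$ be a smooth map between Fr\'echet spaces whose derivatives of all orders are bounded on bounded sets. If $k\in S^{-1}$ and $l\in S^{-m}$ with $m\geq1$, then
\begin{equation}\label{eq:taylor}
\mathcal F(k+l)-\mathcal F(k)-D\mathcal F(0)l=\int_0^1\!\!\int_0^1D^2\mathcal F\big(\tau'(k+\tau l)\big)(k+\tau l,l)\,d\tau'd\tau\in S^{-m-1}.
\end{equation}

Second, any sequence $g_n\in S^{-m-n}(E)$, $n\geq0$, has an \emph{asymptotic sum}. This is a symbol $g$ with $g-\sum_{j<n}g_j\in S^{-m-n}(E)$ for all $n$. To see this, take a smooth $\chi$ equal to $0$ on $B_1$ and to $1$ outside $B_2$. The cutoffs $\chi_R(z)=\prod_{i<j}\chi((z_i-z_j)/R)$ are bounded in $S^0$ uniformly in $R$. They vanish for $d\leq R$ and equal $1$ for $d\geq2R$. As in Borel's lemma, one takes $g=\sum_n\chi_{R_n}g_n$ with $R_n\to\infty$ fast enough.

\subsection{Harmonic Analysis}
The next lemma is a variable-coefficient form of the energy estimate of Chae, Constantin, C\'ordoba, Gancedo, and Wu \cite{CCCGW}. What matters for us is that the quadratic term is of lower order.

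\begin{lemma}[Commutator estimate]\label{lem:comm}
Let $s\geq4$ be an integer, and let $D=\sum_{|\beta|\leq s}c_\beta\p^\beta$ have smooth real coefficients. If $\bar\omega$ and $\xi$ are smooth, real, and supported in $B_R$, then
\[
\Big|\int D\{G*\xi,\bar\omega+\xi\}\,D\xi\,dx\Big|\lesssim\|\xi\|_{H^{s-\sigma}}\|\xi\|_{H^s}+\|\xi\|_{H^4}\|\xi\|_{H^s}^2.
\]
The constant depends on $s$, $R$, and finitely many $C^n(B_{R+1})$ norms of $\bar\omega$ and the $c_\beta$.
\end{lemma}
\begin{proof}
We may assume that the $c_\beta$ are supported in $B_{R+1}$. We may also replace $G$ by $\chi G$, where $\chi\in C_c^\infty$ is radial and equals $1$ on $B_{2R+1}$. The components of $\sK\coloneqq\nabla^\perp(\chi G)*$ are skew-adjoint Fourier multipliers. Their symbols satisfy
\[
|\mathfrak m(\zeta)|\lesssim\jp\zeta^{\alpha-1}\leq\jp\zeta^{1-\sigma},\qquad|\nabla\mathfrak m(\zeta)|\lesssim\jp\zeta^{\alpha-2}\leq\jp\zeta^{-\sigma}.
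\]
Use the second bound when $|\zeta-\zeta'|\leq\jp{\zeta'}/2$ and the first otherwise. This gives $|\mathfrak m(\zeta)-\mathfrak m(\zeta')|\lesssim\jp{\zeta-\zeta'}\jp{\zeta'}^{-\sigma}$. By Young's inequality,
\begin{equation}\label{eq:comm}
\|[c,\sK]g\|_{L^2}\lesssim\|\jp\zeta\hat c\|_{L^1}\|g\|_{H^{-\sigma}}\lesssim\|c\|_{H^3}\|g\|_{H^{-\sigma}}.
\end{equation}
With $u=\sK\xi$ and $\omega=\bar\omega+\xi$, the Leibniz rule gives
\[
D(u\cdot\nabla\omega)=u\cdot\nabla D\xi+(\sK D\xi)\cdot\nabla\omega+\sum_\beta\big([c_\beta,\sK]\p^\beta\xi\big)\cdot\nabla\omega+\mathrm{Rem}.
\]
We pair each term with $D\xi$. The first gives zero, since $u$ is divergence-free. By skew-adjointness, the second gives $\frac12\sum_j\int D\xi\,[\p_j\omega,\sK_j]D\xi$. By \eqref{eq:comm}, the second and third contributions are therefore $\lesssim\|\omega\|_{H^4}\|\xi\|_{H^{s-\sigma}}\|\xi\|_{H^s}$.

The remainder is a combination, with bounded coefficients, of products $\p^\beta u\,\p^{\beta'}\bar\omega$ and $\p^\beta u\,\p^{\beta'}\xi$ with $|\beta|\leq s-1$. Products of the first kind are $O(\|\xi\|_{H^{s-\sigma}})$ in $L^2$. In those of the second kind, $|\beta'|\leq s$ and $|\beta|+|\beta'|\leq s+1$, so
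\[
\jp\zeta^{|\beta|+1}\jp{\zeta'}^{|\beta'|}\leq\jp\zeta^s\jp{\zeta'}^2+\jp\zeta^2\jp{\zeta'}^s.
\]
Their $L^2$ norm is thus $\lesssim\|\jp\zeta^2\hat\xi\|_{L^1}\|\xi\|_{H^s}\lesssim\|\xi\|_{H^4}\|\xi\|_{H^s}$.
\end{proof}

\subsection{Gronwall Inequality}
The following form of Gronwall's inequality lets us argue forward and backward in time at once. Its constant does not depend on $t_0$.

\begin{lemma}\label{lem:gron}
Let $I\subset[1,2t_0]$ be an interval containing $t_0$, and let $r>c\geq0$. Suppose that $v$ is a $C^1$ function on $I$, possibly vector-valued, with
\[
|v(t_0)|\leq Ct_0^{-r},\qquad|\dot v|\leq\Big(\frac ct+\frac C{t^2}\Big)|v|+Ct^{-r-1}.
\]
Then $|v(t)|\lesssim_{c,C,r}t^{-r}$ on $I$.
\end{lemma}
\begin{proof}
Every $\tau$ between $t_0$ and $t$ satisfies $\tau\geq t/2$. The Gronwall factor between $\tau$ and $t$ is therefore at most $e^C(4\tau/t)^c$. Hence
\[
|v(t)|\lesssim(t_0/t)^ct_0^{-r}+\int_{t/2}^\infty(\tau/t)^c\tau^{-r-1}d\tau\lesssim t^{-r}.\qedhere
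\]
\end{proof}

\subsection{Local Well-Posedness for gSQG}
For compactly supported data, \eqref{eq:gSQG} is locally well-posed in $H^s$ for each integer $s\geq4$, in both time directions. See \cite{CMT,CCW} for $\alpha\leq1$ and \cite{CCCGW} for $\alpha>1$. While the $H^4$ norm is bounded, so is the velocity, and the support stays bounded. Lemma \ref{lem:comm} with $\bar\omega=0$ then bounds all higher norms. We use these facts in the following form.

\begin{prop}\label{prop:lwp}
Each datum in $C_c^\infty(\R^2)$ gives rise to a unique classical solution on a maximal open time interval. Its $H^4$ norm is unbounded near any finite endpoint of that interval.
\end{prop}

Classical solutions conserve the Hamiltonian $\mathcal H(\theta)=\frac12\int\theta\,G*\theta\,dx$.

\section{Approximate Solutions}\label{sec:app}
In this section, we construct a family of $N$-vortex states which is invariant under the flow to infinite order in $1/d$.

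\subsection{Setup}
Let $Y$ be the disjoint union of $N$ copies $Y_1,\ldots,Y_N$ of $B_4$. The operations $\cR$, $\Pi$, $\{\cdot,\cdot\}$, and $G*$ act on each disk separately. Let $a$ and $\Theta$ be the functions equal to $a_i$ and $\Theta_i$ on $Y_i$. We define smooth radial functions $w\geq0$ and $\Omega^0$ on $Y$ by
\[
\nabla\Theta=-w\,y,\qquad\nabla(G*\Theta)=-\Omega^0y.
\]
Then $\{g,\Theta\}=w\cR g$ and $\{g,G*\Theta\}=\Omega^0\cR g$ for all $g$.

Let $\cK$ be the space of $N$-tuples of smooth real functions on $\R^2$ supported in $B_5$. Given $k\in S^{-\nu}(\cK)$, let $\Phi_i(z,\cdot)$ be the time-one map of the vector field $\nabla^\perp k_i(z,\cdot)$. It preserves area and maps $B_5$ onto itself, and $\Phi_i-\mathrm{id}\in S^{-\nu}$. We embed $Y$ in the plane by
\[
X(z,y)\coloneqq z_i+\Phi_i(z,y),\qquad y\in Y_i.
\]
The vector field $(D_yX)^{-1}\p_\mu X$ is divergence-free. It therefore equals $\nabla^\perp h_\mu$ for a unique function $h_\mu(z,\cdot)$ on $Y$ vanishing at the center of each disk. Equivalently,
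\begin{equation}\label{eq:h}
\p_\mu(\phi\circ X)=\{h_\mu,\phi\circ X\}\qquad\text{for all }\phi\in C^\infty(\R^2).
\end{equation}
For $b\in\R^{2N}$, we write $b\cdot h=\sum_\mu b_\mu h_\mu$. When $k=0$ we have $h=h^0$, where $b\cdot h^0=b_i\cdot y^\perp$ on $Y_i$. In general, $h-h^0\in S^{-\nu}$.

In the coordinates $X$, the stream function is given by the symmetric operator
\[
\cG_zf(y)\coloneqq\int_YG\big(X(z,y)-X(z,y')\big)f(y')\,dy'.
\]
Let $z(t)$ be a curve in $Z$, and let $\theta(t)$ be supported in the interior of $X(z(t),Y)$. By \eqref{eq:h}, $\theta$ solves \eqref{eq:gSQG} if and only if $f=\theta\circ X$ solves
\begin{equation}\label{eq:f}
\p_tf+\{\cG_zf-\dot z\cdot h,f\}=0.
\end{equation}
Thus $f=a\Theta$ would be an exact solution if $\cG_z(a\Theta)-\dot z\cdot h$ were radial on each disk. The next proposition achieves this to infinite order.

\begin{prop}[Approximate solutions]\label{prop:app}
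There exist $k\in S^{-\nu}(\cK)$ and a vector field $F$ on $Z$, with $F-F^0\in S^{-\nu-1}$, such that
\begin{equation}\label{eq:inv}
\cG_z(a\Theta)-F\cdot h=\Lambda+\rho\quad\text{on }Y,
\end{equation}
where $\Lambda\in S^0$ is radial and $\rho\in S^{-\infty}$. Moreover, $\nabla\Lambda=-a\Omega\,y$, where $\Omega$ is radial and $\Omega-\Omega^0\in S^{-1}$.
\end{prop}

\subsection{The Linearized Operator}
Let $\cV$ be the complex Hilbert space $\Pi L^2(Y,w\,dy)$, with inner product $\jp{\cdot,\cdot}$. Define
\[
\sA_0q\coloneqq\Omega^0q-G*(wq).
\]
This is a bounded self-adjoint operator on $\cV$ which commutes with the rotations of each disk. The following is a version of Arnold's positivity for monotone vortices; compare \cite{GSv} for the Euler equation.

\begin{lemma}[Spectral gap]\label{lem:gap}
We have $\Omega^0>0$ on $Y$. The kernel of $\sA_0$ in $\cV$ is spanned by the functions $h^0_\mu$, and $\sA_0\geq c>0$ on its orthogonal complement.
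\end{lemma}
\begin{proof}
It suffices to consider one disk. Put $d\varrho(r)=w(r)r\,dr$. If $q=g(r)e^{\ii m\vartheta}$ with $m\neq0$, then
\[
G*(wq)=e^{\ii m\vartheta}\int G_m(r,r')g(r')\,d\varrho(r').
\]
For distinct $r,r'>0$, an integration by parts gives
\[
G_m(r,r')=\int_{-\pi}^\pi G(r-r'e^{\ii\vartheta})\cos m\vartheta\,d\vartheta=-\int_{-\pi}^\pi\p_\vartheta\big[G(r-r'e^{\ii\vartheta})\big]\frac{\sin m\vartheta}m\,d\vartheta.
\]
The function $-\p_\vartheta[G(r-r'e^{\ii\vartheta})]$ has the sign of $\sin\vartheta$. Also $|\sin m\vartheta|<|m\sin\vartheta|$ almost everywhere when $|m|\geq2$. Hence $G_{-1}=G_1>0$, and $|G_m|<G_1$ for $|m|\geq2$.

Differentiating $G*\Theta$ shows that $G*(wy)=\Omega^0y$. It follows that
\[
\Omega^0(r)=\int G_1(r,r')\frac{r'}r\,d\varrho(r')>0\quad(r>0),\qquad\Omega^0(0)=-\int y_1\p_1G(y)\,w(y)\,dy>0.
\]
Substituting the first formula and symmetrizing, we find
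\[
\frac{\jp{\sA_0q,q}}{2\pi}=\iint\Big[\frac{G_1}2\Big(\frac{r'}r|g(r)|^2+\frac r{r'}|g(r')|^2\Big)-G_m\operatorname{Re}\big(g(r)\overline{g(r')}\big)\Big]d\varrho(r)\,d\varrho(r').
\]
The integrand is nonnegative. It vanishes almost everywhere exactly when $g=0$, or when $|m|=1$ and $g(r)/r$ is constant. This proves that $\sA_0\geq0$ and identifies the kernel. Finally, $q\mapsto G*(wq)$ is compact on $\cV$, because $G$ is locally integrable and $w$ is bounded. So $\sA_0$ is Fredholm, which gives the gap.
\end{proof}

\begin{lemma}[Solvability]\label{lem:solve}
For real $g\in\Pi C^\infty(Y)$, there exist $l\in\cK$ and $b\in\R^{2N}$, depending linearly and continuously on $g$, such that
\[
a\sA_0\cR l-b\cdot h^0=g\quad\text{on }Y.
\]
If $g$ is even in $y$, then $b=0$.
\end{lemma}
\begin{proof}
Choose $b$ so that $g'\coloneqq a^{-1}(g+b\cdot h^0)$ is orthogonal in $\cV$ to all the $h^0_\mu$. These functions are odd, so $b=0$ if $g$ is even. By Lemma \ref{lem:gap}, there is a unique $q'\perp\ker\sA_0$ with $\sA_0q'=g'$ in $\cV$. Define
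\[
q\coloneqq\big(g'+G*(wq')\big)/\Omega^0\quad\text{on all of }Y.
\]
Then $wq=wq'$, so $\sA_0q=g'$ on $Y$. Convolution with $G$ locally gains $2-\alpha$ derivatives on compactly supported functions. Iterating the formula for $q$, we see that $q\in\Pi C^\infty(Y)$, with continuous dependence on $g$. The smooth function $l(y)=\frac1{2\pi}\int_0^{2\pi}\vartheta\,q(e^{\ii\vartheta}y)\,d\vartheta$ satisfies $\cR l=q$. We extend it to an element of $\cK$ by a continuous linear extension operator.
\end{proof}

\subsection{Conclusion of Proof}
For $k\in S^{-\nu}(\cK)$ and $F\in S^{1-\nu}$, define the residual
\[
\cP[k,F]\coloneqq\Pi\big(\cG_z(a\Theta)-F\cdot h\big).
\]
We claim that if $l,b\in S^{-m}$ with $m\geq\nu$, then
\begin{equation}\label{eq:lin}
\cP[k+l,F+b]-\cP[k,F]-\big(a\sA_0\cR l-b\cdot h^0\big)\in S^{-m-1}.
\end{equation}
To see this, write on $Y_i$
\begin{equation}\label{eq:split}
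\cG_z(a\Theta)=a_i\big(G*(\Theta_i\circ\Phi_i^{-1})\big)\circ\Phi_i+\sum_{j\neq i}a_j\int G\big(z_i-z_j+\Phi_i(y)-\Phi_j(y')\big)\Theta_j(y')\,dy'.
\end{equation}
The first term is a smooth function of $k$, to which \eqref{eq:taylor} applies. Its derivative at $k=0$ in the direction $l$ is
\[
a\{l,G*\Theta\}-aG*\{l,\Theta\}=a\sA_0\cR l.
\]
Replacing $k$ by $k+l$ changes $\Phi$ and $h$ by elements of $S^{-m}$. Moreover, $\nabla G(z_i-z_j+v)\in S^{1-\nu}\subset S^{-1}$ whenever $v\in S^0$ and $|v|\leq10$. So the sum in \eqref{eq:split} changes by an element of $S^{-m-1}$. Lastly, $F$ and $h-h^0$ belong to $S^{-1}$, so $F\cdot h$ changes by $b\cdot h^0$ modulo $S^{-m-1}$. This proves \eqref{eq:lin}.

We start the construction from $(k,F)=(0,F^0)$. The first term of \eqref{eq:split} is then radial, and we expand the sum by Taylor's formula. Since $\int y'\Theta_j(y')\,dy'=0$, the linear term is $\sum_{j\ne i}a_j\nabla G(z_i-z_j)\cdot y=F^0\cdot h^0$. Therefore, on $Y_i$,
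\[
\cP[0,F^0]-\frac12\Pi\sum_{j\neq i}a_j\nabla^2G(z_i-z_j)(y,y)\in S^{-\nu-1}.
\]
The quadratic term belongs to $S^{-\nu}$ and is even. By Lemma \ref{lem:solve} and \eqref{eq:lin}, it is removed by a correction $l_0\in S^{-\nu}$ with $b_0=0$. Inductively, for $n\geq1$, a residual in $S^{-\nu-n}$ is reduced to $S^{-\nu-n-1}$ by corrections $l_n,b_n\in S^{-\nu-n}$.

Let $k$ and $F-F^0$ be asymptotic sums of the $l_n$ and the $b_n$. Comparing with the partial sums by \eqref{eq:lin}, we get $\rho\coloneqq\cP[k,F]\in S^{-\infty}$. Now \eqref{eq:inv} defines a radial function $\Lambda$. By \eqref{eq:split}, $\Lambda\in S^0$ and $\nabla(\Lambda-aG*\Theta)\in S^{-1}$. The assertion about $\Omega$ follows from the formula $a\Omega(y)=-\int_0^1\tau\,(\Delta\Lambda)(\tau y)\,d\tau$. This proves Proposition \ref{prop:app}. \qed

\medskip
From now on $k$ and $F$ are fixed. We write $\bar\theta_z$ for $(a\Theta)\circ X(z,\cdot)^{-1}$, extended by zero to $\R^2$.

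\section{Adiabatic Invariant}\label{sec:ad}
In this section, we construct an almost conserved quadratic form for the linearized equation.

\subsection{Setup}
Linearize \eqref{eq:f} at $a\Theta$ with $\dot z=F(z)$, and neglect $\rho$. A perturbation of the form $wq$ then evolves by $\p_tq=\sL(z)q$, where
\[
\sL(z)\coloneqq\sJ\sA(z),\qquad\sJ\coloneqq a\cR,\qquad\sA(z)q\coloneqq\Pi\big(\Omega q-\cG_z(wq)\big).
\]
On $\cV$, the operator $\sA(z)$ is bounded and self-adjoint. The operator $\sJ$ is skew-adjoint with bounded inverse, since it acts on the angular mode $m\neq0$ of $Y_i$ as multiplication by $\ii a_im$.

For $r\in\R$, let $\cV^r$ be the space with norm $\||\sJ|^rq\|_{\cV}$, and abbreviate $\|q\|_*\coloneqq\|q\|_{\cV^{-1/2}}$. By duality between $\cV^{1/2}$ and $\cV^{-1/2}$,
\begin{equation}\label{eq:dual}
\Big|\int_Y\phi\,wq\,dy\Big|\lesssim\|\phi\|_{H^1(Y)}\|q\|_*.
\end{equation}

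\begin{prop}[Adiabatic invariant]\label{prop:ad}
If $d_0$ is large enough, there are real-valued quadratic forms $\cN(z,\cdot)$, $z\in Z$, with the following properties for real $q\in\Pi C^\infty(Y)$.
\begin{enumerate}[(i)]
\item Uniformly in $z$,
\[
\|q\|_*^2\lesssim|\cN(z,q)|+\sum_\mu\Big|\int_Yh_\mu\,wq\,dy\Big|^2.
\]
\item If $z(t)$ and $q(t)$ are smooth, with $\dot z=F(z)+b$ and $\p_tq=\sL(z)q+g$, then for every $n$,
\[
\Big|\frac d{dt}\cN(z,q)\Big|\lesssim_n\|q\|_*\|g\|_*+\big(|b|+d(z)^{-n}\big)\|q\|_*^2.
\]
\end{enumerate}
\end{prop}

Let $\fB$ be the Fr\'echet algebra of operators which are bounded on every $\cV^r$. Let $\fS$ be the Fr\'echet space of operators which are bounded from $\cV^{-r}$ to $\cV^r$ for every $r$. Elements of $\fS$ are smoothing in the angle only. The space $\fS$ is an ideal of $\fB$, and it is preserved by left and right multiplication by $\sJ$.

Write $\sJ\sA_0=\ii\sT$. The operator $\sT$ is self-adjoint and equals $a_im\sA_0$ on the mode $m$ of $Y_i$. Let $P_+$, $P_0$, $P_-$ be its spectral projections onto $(0,\infty)$, $\{0\}$, $(-\infty,0)$, and let $Q\coloneqq1-P_+$. They commute with $\sJ$. By Lemma \ref{lem:gap},
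\begin{equation}\label{eq:gap}
\sT\geq c>0\ \text{ on }P_+\cV,\qquad\sT\leq0\ \text{ on }Q\cV.
\end{equation}
Moreover, $P_0\in\fS$ is the projection onto the span of the $h^0_\mu$. We have $P_+=E_+-E_+P_0$, where $E_+$ is the projection onto the modes with $a_im>0$.

\subsection{Estimate for $\sA-\sA_0$}
The perturbation $\sJ(\sA-\sA_0)$ is unbounded. The point of the next lemma is that the part of it which couples $P_+\cV$ to $Q\cV$ is smoothing.

\begin{lemma}\label{lem:op}
If $d_0$ is large enough, then $\sA-\sA_0\in S^{-1}(\fB)$ and $[\sA-\sA_0,P_+]\in S^{-1}(\fS)$. In addition, $\cG_z$ and $[\cR,\cG_z]$ are bounded on $L^2(Y)$, uniformly in $z$.
\end{lemma}
\begin{proof}
Multiplication by $\Omega-\Omega^0$ belongs to $S^{-1}(\fB)$ and commutes with $E_+$. For $i\neq j$, the kernel of $\cG_z$ on $Y_i\times Y_j$ is the constant $G(z_i-z_j)$ plus an element of $S^{-1}(C^\infty(Y_i\times Y_j))$. The constant is annihilated by $\Pi$. Since $w$ is radial, we may integrate by parts in the angle, and the rest contributes an element of $S^{-1}(\fS)$.

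On $Y_i\times Y_i$, put $\phi=\Phi_i-\mathrm{id}\in S^{-\nu}$. For large $d_0$, its Lipschitz constant is at most $1/2$. The kernel of $\cG_z-G*$ is
\[
\Gamma(y,y')=\int_0^1\nabla G\big(y-y'+\tau(\phi(y)-\phi(y'))\big)\cdot(\phi(y)-\phi(y'))\,d\tau.
\]
The operators $\p_z$ and $\cR_y+\cR_{y'}$ map a difference $\psi(y)-\psi(y')$ to a difference of the same kind. Hence they do not worsen the singularity:
\begin{equation}\label{eq:kernel}
|\p_z^\beta(\cR_y+\cR_{y'})^n\Gamma(y,y')|\lesssim_{\beta,n}d^{-\nu-|\beta|}|y-y'|^{-\alpha}.
\end{equation}
Applying $\cR_y+\cR_{y'}$ to a kernel amounts to commuting the operator with $\cR$. Since $\alpha<2$, Schur's test applies to \eqref{eq:kernel}, and the last assertion of the lemma follows. It also follows that the block of $q\mapsto\int\p_z^\beta\Gamma\,wq\,dy'$ from mode $m'$ to mode $m$ has norm $\lesssim_{\beta,n}d^{-\nu-|\beta|}\jp{m-m'}^{-n}$ for all $n$. So this part of $\sA-\sA_0$ belongs to $S^{-1}(\fB)$. Its commutator with $E_+$ contains only blocks with $mm'<0$. For these $|m-m'|=|m|+|m'|$, so the commutator belongs to $S^{-1}(\fS)$. Since $P_+-E_+\in\fS$, the proof is complete.
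\end{proof}

\subsection{The Positive Frequency Projection}
For an operator depending on $z$, define
\[
\cD\sP\coloneqq F\cdot\p_z\sP-[\sL,\sP].
\]
This is a derivation. By Lemma \ref{lem:op}, $\cD P_+=-\sJ[\sA-\sA_0,P_+]\in S^{-1}(\fS)$. By the same lemma, $\cD$ preserves $S^{-m}(\fS)$, and
\begin{equation}\label{eq:DZ}
\cD\sZ+[\ii\sT,\sZ]\in S^{-m-1}(\fS)\qquad\text{for }\sZ\in S^{-m}(\fS).
\end{equation}
The following construction is modeled on \cite{Nen}.

\begin{lemma}\label{lem:proj}
There exists $\sP$ with $\sP-P_+\in S^{-1}(\fS)$ and $\cD\sP\in S^{-\infty}(\fS)$.
\end{lemma}
\begin{proof}
In this proof, $S^{-m}$ means $S^{-m}(\fS)$. Suppose that for some $m\geq1$ we have found $\sP\in P_++S^{-1}$ with
\begin{equation}\label{eq:ind}
\sP^2-\sP\in S^{-m},\qquad\cD\sP\in S^{-m}.
\end{equation}
For $m=1$, we can take $\sP=P_+$. We show that a correction in $S^{-m}$ improves $m$ to $m+1$. The lemma then follows by asymptotic summation.

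Let $\sB=\sP^2-\sP$ and $\sP'=\sP+(1-2\sP)\sB$. A direct computation gives
\[
\sP'^2-\sP'=\sB^2(4\sB-3)\in S^{-m-1},
\]
while $\sC\coloneqq\cD\sP'$ still belongs to $S^{-m}$. Applying $\cD$ to the last display yields $\sC\sP'+\sP'\sC-\sC\in S^{-m-1}$. We may replace $\sP'$ by $P_+$ here. Hence $P_+\sC P_+$ and $Q\sC Q$ belong to $S^{-m-1}$.

To remove the other two blocks of $\sC$, set
\[
\sZ\coloneqq-\ii\int_0^\infty e^{-\tau\sT}P_+\sC Qe^{\tau\sT}\,d\tau+\ii\int_0^\infty e^{\tau\sT}Q\sC P_+e^{-\tau\sT}\,d\tau.
\]
By \eqref{eq:gap}, the operators $e^{-\tau\sT}P_+$ and $e^{\tau\sT}Q$ have norms at most $e^{-c\tau}$ and $1$ on every $\cV^r$. Thus $\sZ\in S^{-m}$. Differentiating the integrands in $\tau$ shows that
\[
[\ii\sT,\sZ]=P_+\sC Q+Q\sC P_+.
\]
By \eqref{eq:DZ}, $\cD(\sP'+\sZ)\in S^{-m-1}$. Since $P_+\sZ+\sZ P_+=\sZ$, we also have $(\sP'+\sZ)^2-(\sP'+\sZ)\in S^{-m-1}$. So $\sP'+\sZ$ satisfies \eqref{eq:ind} with $m+1$ in place of $m$.
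\end{proof}

\subsection{Conclusion of Proof}
The Hermitian form $\jp{\ii\sJ^{-1}\cdot,\cdot}$ is bounded on $\cV^{-1/2}$. Define
\[
\cN(z,q)\coloneqq\jp{\ii\sJ^{-1}\sP(z)q,\sP(z)q}.
\]
On $P_+\cV$ we have $\ii\sJ^{-1}=|\sJ|^{-1}$, so $\cN(z,q)=\|P_+q\|_*^2+O(d^{-1})\|q\|_*^2$. Complex conjugation interchanges $P_+$ and $P_-$. For real $q$, therefore,
\[
\|q\|_*^2=2\|P_+q\|_*^2+\|P_0q\|_*^2.
\]
By \eqref{eq:dual} and $h-h^0\in S^{-\nu}$,
\[
\|P_0q\|_*\lesssim\sum_\mu\Big|\int_Yh^0_\mu\,wq\,dy\Big|\lesssim\sum_\mu\Big|\int_Yh_\mu\,wq\,dy\Big|+d^{-1}\|q\|_*.
\]
Taking $d_0$ large, we obtain (i).

For (ii), the function $v=\sP(z)q$ satisfies
\[
\p_tv=\sL v+(\cD\sP+b\cdot\p_z\sP)q+\sP g,
\]
and $\frac d{dt}\cN=2\operatorname{Re}\jp{\ii\sJ^{-1}\p_tv,v}$. The term $\sL v$ contributes $2\operatorname{Re}\jp{\ii\sA v,v}$, which vanishes because $\sA$ is self-adjoint. The other terms are bounded by Lemma \ref{lem:proj}. This proves Proposition \ref{prop:ad}. \qed

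\section{Bootstrapped Stability Estimate}\label{sec:boot}
We now show that a solution which starts close to the family $\bar\theta_z$ stays close to it, and hence stays smooth.

\subsection{Setup}
For $\theta\in C_c^\infty(\R^2)$ supported in the interior of $X(z,Y)$, put
\[
\eta\coloneqq\theta\circ X(z,\cdot)-a\Theta,\qquad\Xi_\mu(z,\theta)\coloneqq\int_Yh_\mu\eta\,dy.
\]
Sobolev norms of $\eta$ are those of its components, extended by zero to $\R^2$. By \eqref{eq:h},
\begin{equation}\label{eq:dXi}
\p_{\mu'}\Xi_\mu=\int_Y\{h_\mu,h_{\mu'}\}(a\Theta+\eta)\,dy+\int_Y(\p_{\mu'}h_\mu)\eta\,dy.
\end{equation}
Up to $O(d^{-1}+\|\eta\|_{L^2})$, this is the block-diagonal matrix with blocks $a_i\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. We fix $d_0$ large and $c_0>0$ small, so that it has a uniformly bounded inverse whenever $\|\eta\|_{H^4}\leq c_0$.

\begin{mydef}
A pair $(\theta,z)$ as above is a \emph{modulated state} if $\eta$ is supported in $\{|y|\leq3\}$, $\|\eta\|_{H^4}\leq c_0$, and $\Xi(z,\theta)=0$. A \emph{modulated solution} is a smooth curve $(\theta(t),z(t))$ of modulated states such that $\theta$ solves \eqref{eq:gSQG}. For a modulated solution, we write $b\coloneqq\dot z-F(z)$.
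\end{mydef}

We prescribe the data at a large time $t_0$ and measure all quantities in powers of $t$. Theorem \ref{thm:main} will use the interval $[t_0,2t_0]$, and Theorem \ref{thm:global} the times before $t_0$.

\begin{prop}[Stability]\label{prop:boot}
There exists $p_*\geq3$ such that for each $\kappa>0$ there is a $t_*\geq1$ with the following property. Let $t_0>t_*$, and let $(\theta^0,z^0)$ be a modulated state with
\[
d(z^0)>t_0^\kappa,\qquad\supp\eta^0\subset\{|y|\leq5/2\},\qquad\|\eta^0\|_{H^4}\leq t_0^{-2p_*}.
\]
Then there is a modulated solution on an interval $[t_-,t_+]\subset[t_*,2t_0]$ containing $t_0$, equal to $(\theta^0,z^0)$ at $t_0$, such that:
\begin{enumerate}[(i)]
\item $d(z(t))\geq t^\kappa$ and $\|\eta(t)\|_{H^4}\leq t^{-p_*}$ on $[t_-,t_+]$;
\item either $t_-=t_*$ or $d(z(t_-))=t_-^\kappa$, and either $t_+=2t_0$ or $d(z(t_+))=t_+^\kappa$;
\item if $\eta^0=0$, then $\|\eta(t)\|_{H^s}+|b(t)|\leq C_{s,p,\kappa}\,t^{-p}$ for all $s$ and $p$, with constants independent of $t_0$ and $z^0$.
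\end{enumerate}
\end{prop}

The proposition follows from an a priori estimate which improves on its own hypothesis.

\begin{lemma}[A priori estimate]\label{lem:apriori}
For each integer $s\geq4$ there exists $p_s\geq3$ such that the following holds for all $p\geq p_s$, $A\geq1$, and $\kappa>0$. Let $(\theta,z)$ be a modulated solution on an interval $I\subset[1,2t_0]$ containing $t_0$. Suppose that
\[
d(z(t))\geq t^\kappa\quad\text{and}\quad\|\eta(t)\|_{H^4}\leq At^{-p}\quad\text{on }I,\qquad\|\eta(t_0)\|_{H^s}\leq At_0^{-2p}.
\]
Then $\|\eta(t)\|_{H^s}+|b(t)|\lesssim_{s,p,A,\kappa}t^{-p-1}$ on $I$.
\end{lemma}

We prove the lemma in the next three subsections, where $p\geq3$ and implicit constants depend on $s,p,A,\kappa$. Since $d\geq t^\kappa$, every element of $S^{-\infty}$ is $O(t^{-2p})$. By \eqref{eq:f} and \eqref{eq:inv},
\begin{equation}\label{eq:eta}
\p_t\eta+\{\Lambda,\eta\}+\{W,a\Theta+\eta\}=0,\qquad W\coloneqq\cG_z\eta-b\cdot h+\rho.
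\end{equation}
Here $\{\Lambda,\eta\}=-a\Omega\cR\eta$ and $\{W,a\Theta\}=aw\cR W$.

\subsection{Estimate for $b$}
We first derive an identity for $h_\mu$. From \eqref{eq:h} and $\cG_z(a\Theta)=(G*\bar\theta_z)\circ X$, we have
\[
\p_\mu\cG_z(a\Theta)=\{h_\mu,\cG_z(a\Theta)\}-\cG_z\{h_\mu,a\Theta\}.
\]
The symmetry of $\p_\mu\p_{\mu'}X$ and the Jacobi identity show that
\[
c_{\mu\mu'}\coloneqq\p_{\mu'}h_\mu-\p_\mu h_{\mu'}+\{h_\mu,h_{\mu'}\}
\]
has zero bracket with $X$. It is therefore constant on each disk, and it is bounded in $z$. Differentiating \eqref{eq:inv} and using these two relations, we obtain
\begin{equation}\label{eq:adj}
\begin{split}
&F\cdot\p_zh_\mu+\{\Lambda,h_\mu\}+\cG_z\{h_\mu,a\Theta\}\\
&\qquad=-(\p_\mu F)\cdot h+\Big(\sum_{\mu'}F_{\mu'}c_{\mu\mu'}-\p_\mu\Lambda\Big)+\big(\{h_\mu,\rho\}-\p_\mu\rho\big).
\end{split}
\end{equation}
On the right-hand side, the first term is orthogonal to $\eta$ in $L^2(Y)$, the second is radial and bounded, and the third belongs to $S^{-\infty}$.

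Now differentiate $\int_Yh_\mu\eta\,dy=0$ in time. Using \eqref{eq:eta}, \eqref{eq:dXi}, and the symmetry of $\cG_z$, we get
\[
\begin{split}
-\sum_{\mu'}b_{\mu'}\p_{\mu'}\Xi_\mu={}&\int_Y\eta\big(F\cdot\p_zh_\mu+\{\Lambda,h_\mu\}+\cG_z\{h_\mu,a\Theta\}\big)dy\\
&+\int_Y\{\cG_z\eta,h_\mu\}\eta\,dy+\int_Y\{\rho,h_\mu\}(a\Theta+\eta)\,dy.
\end{split}
\]
By \eqref{eq:adj} and the invertibility of \eqref{eq:dXi},
\begin{equation}\label{eq:b}
|b|\lesssim\|(1-\Pi)\eta\|_{L^2}+\|\eta\|_{H^4}^2+t^{-2p}\lesssim\|(1-\Pi)\eta\|_{L^2}+t^{-2p}.
\end{equation}
In particular $|b|\lesssim t^{-p}$, and hence
\begin{equation}\label{eq:W}
\|W\|_{H^4(Y)}\lesssim t^{-p}.
\end{equation}

\subsection{Estimate for $\|\eta\|_{H^{-1}}$}
The perturbation $\eta$ need not be divisible by $w$, so we split it. Let $q$ solve the linear transport equation
\[
\p_tq-a\Omega\cR q=-a\cR W\quad\text{on }I\times Y,\qquad q(t_0)=0.
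\]
Its characteristics are circles, so $q$ is smooth and real, and $q=\Pi q$. Set $\tilde\eta\coloneqq\eta-wq$. Since $w$ is radial, \eqref{eq:eta} gives
\[
\p_t\tilde\eta-a\Omega\cR\tilde\eta=-\{W,\eta\},\qquad\tilde\eta(t_0)=\eta(t_0).
\]
The flow of the left-hand side preserves the $L^2$ norm and commutes with $\cR$. By \eqref{eq:W}, $\|\{W,\eta\}\|_{H^1}\lesssim t^{-2p}$. Integrating from $t_0$, and recalling that $t\leq2t_0$, we find
\begin{equation}\label{eq:tilde}
\|\tilde\eta\|_{L^2}+\|\cR\tilde\eta\|_{L^2}\lesssim t^{1-2p}.
\end{equation}
Since $(1-\Pi)\eta=(1-\Pi)\tilde\eta$, estimate \eqref{eq:b} improves to
\begin{equation}\label{eq:b2}
|b|\lesssim t^{1-2p}.
\end{equation}

Substituting $\eta=wq+\tilde\eta$ in $W$, we can rewrite the equation for $q$ as
\[
\p_tq=\sL(z)q+g,\qquad g=-a\cR(\cG_z\tilde\eta-b\cdot h+\rho).
\]
By the last assertion of Lemma \ref{lem:op}, together with \eqref{eq:tilde} and \eqref{eq:b2}, we have $\|g\|_*\lesssim\|g\|_{L^2(Y)}\lesssim t^{1-2p}$. The condition $\Xi=0$ says that $\int h_\mu wq=-\int h_\mu\tilde\eta$. Proposition \ref{prop:ad} therefore yields
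\[
\|q\|_*^2\lesssim|\cN|+t^{2-4p},\qquad|\dot\cN|\lesssim t^{1-2p}\big(\|q\|_*+\|q\|_*^2\big)\lesssim t^{-2}|\cN|+t^{4-4p}.
\]
Since $\cN$ vanishes at $t_0$, Lemma \ref{lem:gron} gives $|\cN|\lesssim t^{5-4p}$. By \eqref{eq:dual} and \eqref{eq:tilde},
\begin{equation}\label{eq:weak}
\|\eta\|_{H^{-1}}\lesssim\|q\|_*+\|\tilde\eta\|_{L^2}\lesssim t^{3-2p}.
\end{equation}

\subsection{Estimate for $\|\eta\|_{H^s}$}
Let $\nabla^j$ denote the tensor of all derivatives of order $j$, and define
\[
E_s(t)\coloneqq\sum_{j+l=s}t^{2l}\|\nabla^j\cR^l\eta(t)\|_{L^2}^2.
\]
By Poincar\'e's inequality, $\|\eta\|_{H^s}^2\lesssim E_s\lesssim t^{2s}\|\eta\|_{H^s}^2$. Differentiating the weights contributes at most $2sE_s/t$ to $|\dot E_s|$. We divide the contribution of \eqref{eq:eta} into three parts.

\begin{itemize}[leftmargin=*]
\item \emph{The shear.} With $v=\cR^l\eta$, we must bound $t^{2l}\int\nabla^j(a\Omega\cR v):\nabla^jv$. Rotation invariance of the tensor norm gives $\nabla^j\cR v:\nabla^jv=\frac12\cR|\nabla^jv|^2$. So the term in which no derivative falls on $\Omega$ integrates to zero. The other terms occur only for $j\geq1$. By Poincar\'e's inequality, they are bounded by a constant times
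\[
t^{2l}\|\nabla^{j-1}\cR^{l+1}\eta\|_{L^2}\|\nabla^j\cR^l\eta\|_{L^2}\leq E_s/t.
\]
Together with the weights, this gives $c_sE_s/t$, where $c_s$ is independent of $p$, $A$, and $\kappa$.

\item \emph{The self-interaction.} On $Y_i$, write $W=(G*\xi)\circ\Phi_i+W'$ with $\xi=\eta_i\circ\Phi_i^{-1}$. With $\bar\omega=a_i\Theta_i\circ\Phi_i^{-1}$, we have
\[
\{(G*\xi)\circ\Phi_i,a\Theta+\eta\}=\{G*\xi,\bar\omega+\xi\}\circ\Phi_i.
\]
Under the area-preserving change of variables $\Phi_i$, each component of $\nabla^j\cR^l$ becomes a differential operator of order $s$. Its coefficients and their derivatives are locally bounded, uniformly in $z$. By Lemma \ref{lem:comm}, this part contributes
\[
\lesssim t^{2s}\big(\|\eta\|_{H^{s-\sigma}}\|\eta\|_{H^s}+t^{-p}\|\eta\|_{H^s}^2\big).
\]

\item \emph{The remaining field.} The function $W'$ consists of $-b\cdot h+\rho$ and the fields generated by the $\eta_j$ with $j\neq i$. The latter have uniformly smooth kernels. By \eqref{eq:b2} and \eqref{eq:weak}, $\|W'\|_{C^{s+1}}\lesssim t^{3-2p}$. The term with $s+1$ derivatives on $\eta$ integrates to zero, since $\nabla^\perp W'$ is divergence-free. So this part contributes $\lesssim t^{2s+3-2p}(\|\eta\|_{H^s}+\|\eta\|_{H^s}^2)$.
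\end{itemize}

Splitting frequencies at $\jp\zeta=L$ gives $\|\eta\|_{H^{s-\sigma}}\leq L^{-\sigma}\|\eta\|_{H^s}+L^{s+1}\|\eta\|_{H^{-1}}$. We choose $L^\sigma=t^{2s+2}$ and set $m_s\coloneqq2s+2(s+1)^2/\sigma$. By \eqref{eq:weak},
\[
t^{2s}\|\eta\|_{H^{s-\sigma}}\lesssim t^{-2}\|\eta\|_{H^s}+t^{m_s+3-2p}.
\]
Now put $p_s\coloneqq m_s+c_s+6$. Collecting the three parts and using Young's inequality, we obtain for $p\geq p_s$ that
\[
|\dot E_s|\leq\Big(\frac{c_s}t+\frac C{t^2}\Big)E_s+Ct^{2m_s+8-4p}\leq\Big(\frac{c_s}t+\frac C{t^2}\Big)E_s+Ct^{-2p-3}.
\]
Also $E_s(t_0)\lesssim t_0^{2s-4p}\leq t_0^{-2p-2}$. Since $2p+2>c_s$, Lemma \ref{lem:gron} gives $E_s\lesssim t^{-2p-2}$. Together with \eqref{eq:b2}, this proves Lemma \ref{lem:apriori}. \qed

\subsection{Conclusion of Proof}
We prove Proposition \ref{prop:boot} with $p_*=p_4$. Take $t_*$ so large that $t_*^\kappa>d_0$ and $t_*^{-p_*}<c_0$. By Proposition \ref{prop:lwp} and the implicit function theorem applied to $\Xi(z,\theta(t))=0$, there is a modulated solution near $t_0$. Let $I\subset[t_*,2t_0]$ be the maximal interval on which it can be continued subject to (i).

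Apply Lemma \ref{lem:apriori} on $I$ with $s=4$, $p=p_*$, and $A=1$. For large $t_*$, it gives
\[
\|\eta(t)\|_{H^4}\leq Ct^{-p_*-1}\leq\tfrac12t^{-p_*}.
\]
The function $a\Theta+\eta$ is transported by $\nabla^\perp(\Lambda+W)$. Since $\Lambda$ is radial, \eqref{eq:W} shows that the radial component of this field is $O(t^{-p_*})$. Along any trajectory, $|y|$ therefore changes by $O(t_*^{1-p_*})$. For large $t_*$, it follows that $\supp\eta\subset\{|y|\leq11/4\}$ on $I$.

Both $\|\theta\|_{H^4}$ and $\dot z$ are bounded on $I$. By Proposition \ref{prop:lwp}, $\theta$ extends as a classical solution to a neighborhood of the closure of $I$. By the implicit function theorem, so does $z$. The bounds on the size and support of $\eta$ have been strictly improved. Hence $I$ is closed, and an endpoint of $I$ inside $(t_*,2t_0)$ must be a time at which $d(z)=t^\kappa$. This proves (i) and (ii).

If $\eta^0=0$, the hypothesis of Lemma \ref{lem:apriori} at $t_0$ holds for all $s$ and $p$. Applying the lemma repeatedly with $s=4$ and $p=p_*,p_*+1,\ldots$, we get $\|\eta\|_{H^4}\lesssim_{p,\kappa}t^{-p}$ for every $p$. One more application, with arbitrary $s$ and $p\geq p_s$, gives (iii). \qed

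\section{Proofs of the Main Results}\label{sec:pf}
\subsection{Proof of Theorem \ref{thm:main}}
Define the initial data by
\[
\theta_\ep^0(x)\coloneqq\ep^{-2}\,\bar\theta_{x^0/\ep}(x/\ep).
\]
They do not depend on $K$ or $\gamma$. Given $K$ and $\gamma$, set
\[
t_0\coloneqq\ep^{-K-\nu},\qquad\kappa\coloneqq\frac{1-\gamma}{2(K+\nu)},\qquad M\coloneqq2p_*(K+\nu)+1.
\]
A function $\theta_\ep$ solves \eqref{eq:gSQG} if and only if $\theta(t,x)\coloneqq\ep^2\theta_\ep(\ep^\nu(t-t_0),\ep x)$ does. The interval $[0,\ep^{-K}]$ corresponds to $[t_0,2t_0]$. The rescaled datum is $\theta^0=\bar\theta_{x^0/\ep}+\varphi$, where $\varphi$ is supported in $\bigcup_i(x_i^0/\ep+B_2)$ and $\|\varphi\|_{H^4}\lesssim\ep^M$.

\begin{description}[leftmargin=*]
\item[Existence.] If $\varphi=0$, we take $z^0=x^0/\ep$, so that $\eta^0=0$. In general, $\Xi(x^0/\ep,\theta^0)=O(\ep^M)$, and the matrix \eqref{eq:dXi} has a bounded inverse at this point. The second derivatives of $\Xi(\cdot,\theta^0)$ are uniformly bounded on a ball of fixed radius around it. By the inverse function theorem, there is $z^0=x^0/\ep+O(\ep^M)$ with $\Xi(z^0,\theta^0)=0$. Then
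\[
\eta^0=(\bar\theta_{x^0/\ep}-\bar\theta_{z^0}+\varphi)\circ X(z^0,\cdot).
\]
For small $\ep$, it is supported in $\{|y|\leq5/2\}$ and satisfies $\|\eta^0\|_{H^4}\leq C\ep^M\leq t_0^{-2p_*}$. Moreover, $d(z^0)\sim\ep^{-1}$ exceeds $t_0^\kappa=\ep^{-(1-\gamma)/2}$. So Proposition \ref{prop:boot} applies, and we set $T_\ep\coloneqq\ep^\nu(t_+-t_0)$. On $[t_0,t_+]$,
\begin{equation}\label{eq:final}
d(z(t))\geq\ep^{-(1-\gamma)/2},\qquad\|\eta(t)\|_{H^s}\lesssim_s\ep^\nu.
\end{equation}
The second bound holds for $s=4$ in general, and for all $s$ if $\varphi=0$.

\item[The cores.] Write $\theta=\sum_i\theta_i$ with $\theta_i$ supported in $X(z,Y_i)$. Each $\theta_i$ is transported by $u$, so its integral remains $a_i$. Let
\[
c_i\coloneqq a_i^{-1}\int x\,\theta_i\,dx,\qquad\omega_i\coloneqq a_i^{-1}\theta_i(c_i+\cdot).
\]
Since $\Phi_i-\mathrm{id}\in S^{-\nu}$, estimate \eqref{eq:final} gives
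\[
|c_i-z_i|+\|\omega_i-\Theta_i\|_{H^s}\lesssim_sd(z)^{-\nu}+\ep^\nu,
\]
and $\supp\omega_i\subset B_4$. In the original time variable, put $x_i^\ep=\ep c_i$ and $\omega_i^\ep=\omega_i$. Then $d(x^\ep)\sim\ep\,d(z)$. We obtain \eqref{eq:form}, assertion (ii), and the bound on $x^\ep(0)-x^0$. If $t_+<2t_0$, then $\delta(T_\ep)\lesssim\ep t_+^\kappa\lesssim\ep^{(1+\gamma)/2}$. This proves (i).

\item[The centers.] Since $\nabla^\perp G*$ is skew-adjoint, a core does not move its own center. Hence
\[
\dot c_i=\sum_{j\neq i}a_j\iint\nabla^\perp G(c_i-c_j+y-y')\,\omega_i(y)\,\omega_j(y')\,dy\,dy'.
\]
The $\omega_i$ have integral $1$ and vanishing first moments. By Taylor's formula, $\dot c=F^0(c)+O(d(c)^{-3-\alpha})$. Undoing the scaling gives (iii). \qed
\end{description}

\subsection{Proof of Corollary \ref{cor:main}}
For (a), let $d_T>0$ be the minimum of $d(x(t))$ on $[0,T]$. Consider times $t\leq\min\{T,T_\ep\}$. As long as $|x^\ep-x|\leq d_T/4$, assertion (iii) and Gronwall's inequality give $|x^\ep-x|\leq C_T\ep^2$. For small $\ep$, this bound thus holds at all these times. So $\delta$ is bounded below there, and (i) forces $T_\ep\geq T$. The weak-* convergence follows from \eqref{eq:form} and (ii).

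For (b), note that $\ep/\delta(t)\to0$ uniformly on $[0,T_\ep]$, by \eqref{eq:final}. Insert \eqref{eq:form} in the Hamiltonian. Using (ii) for the diagonal terms and Taylor's formula for the others, we get
\[
\mathcal H(\theta_\ep(t))=\ep^{-\alpha}\sum_ia_i^2\mathcal H(\Theta_i)+\frac12\sum_{i\neq j}a_ia_jG\big(x_i^\ep(t)-x_j^\ep(t)\big)+O\big(\ep^2\delta(t)^{-2-\alpha}\big).
\]
The left-hand side and the first sum do not depend on $t$, and all the products $a_ia_j$ are positive. Comparing with $t=0$, we obtain
\[
\delta(t)^{-\alpha}\lesssim1+(\ep/\delta(t))^2\,\delta(t)^{-\alpha}.
\]
Hence $\delta(t)\gtrsim1$, and (i) gives $T_\ep=\ep^{-K}$. \qed

\subsection{Proof of Theorem \ref{thm:global}}
We first find an exact trajectory of $F$ near $x(t)$. We then solve \eqref{eq:gSQG} backward from a sequence of times tending to infinity, following the compactness scheme of Merle \cite{Merle} and Martel \cite{Martel}.

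\begin{description}[leftmargin=*]
\item[The trajectory.] Write $\bar z(t)=x(t)+t^{\ii\lambda}\zeta(\tau)$ with $\tau=\log t$. For complex $\varsigma\neq0$, we have $F^0(\varsigma z)=\varsigma|\varsigma|^{-\nu}F^0(z)$. So the equation $\dot{\bar z}=F(\bar z)$ becomes
\[
\zeta'=-\ii\lambda\zeta+t^{1/\nu}\big[F^0(\xi+t^{-1/\nu}\zeta)-F^0(\xi)\big]+t^{1-\ii\lambda}(F-F^0)(\bar z)\eqqcolon\sM\zeta+g(\tau,\zeta),
\]
where $\sM=DF^0(\xi)-\ii\lambda$ is a constant real-linear map. Since $F-F^0\in S^{-\nu-1}$, we have $|g|+|\p_\zeta g|\lesssim e^{-\tau/\nu}$ for $|\zeta|\leq1$ and large $\tau$.

After increasing $r<1/\nu$ slightly, we may assume that no eigenvalue of $\sM$ has real part $-r$. Let $\pi_<$ and $\pi_>$ be the spectral projections for real parts below and above $-r$. Consider
\[
\zeta(\tau)=\int_{\tau_1}^\tau e^{(\tau-\tau')\sM}\pi_<\,g(\tau',\zeta(\tau'))\,d\tau'-\int_\tau^\infty e^{(\tau-\tau')\sM}\pi_>\,g(\tau',\zeta(\tau'))\,d\tau'.
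\]
Both kernels are $O(e^{-r(\tau-\tau')})$ on their ranges of integration. For large $\tau_1$, the right-hand side is therefore a contraction of the unit ball for the norm $\sup_{\tau\geq\tau_1}e^{r\tau}|\zeta(\tau)|$. Its fixed point gives a trajectory with $|\bar z(t)-x(t)|\leq t^{-r}$ for large $t$. In particular, $d(\bar z(t))\sim t^{1/\nu}$.

\item[Uniform estimates.] For large integers $n$, apply Proposition \ref{prop:boot} with $\kappa=1/(2\nu)$, $t_0=n$, $z^0=\bar z(n)$, and $\eta^0=0$. Call the resulting modulated solution $(\theta_n,z_n)$. Since $\p_zF\in S^{-\nu}$, there is a constant $c$ such that $|\p_zF|\leq c/t$ within distance $1$ of $\bar z(t)$, for large $t$. As long as $|z_n-\bar z|\leq1$, Proposition \ref{prop:boot}(iii) gives
\[
\Big|\frac d{dt}(z_n-\bar z)\Big|\leq\frac ct|z_n-\bar z|+Ct^{-c-2}.
\]
By Lemma \ref{lem:gron}, $|z_n-\bar z|\leq C't^{-c-1}$, with $C'$ independent of $n$. Choose $T_0>t_*$ so large that, for $t\geq T_0$, this bound is below $1/2$ and implies $d(z_n)>t^\kappa$. By continuity and Proposition \ref{prop:boot}(ii), $\theta_n$ exists on $[T_0,n]$. On this interval, uniformly in $n$,
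\[
\Big\|\theta_n(t)-\sum_ia_i\Theta_i(\cdot-x_i(t))\Big\|_{H^s}\lesssim_s|z_n-x|+d(z_n)^{-\nu}+\|\eta_n\|_{H^s}\lesssim_st^{-r}.
\]
After increasing $T_0$, we also have $\supp\theta_n(t)\subset\bigcup_i(x_i(t)+B_4)$.

\item[The limit.] By the equation, all space-time derivatives of $\theta_n$ are bounded uniformly in $n$. A subsequence converges in $C^\infty_{loc}([T_0,\infty)\times\R^2)$. The limit is a classical solution with the stated bounds. \qed
\end{description}

\begin{remark}[Expanding triples]\label{rem:triangle}
Self-similar motions of three vortices are well known, and we recall why they exist for every $\alpha$. Let $\ell_i$ be the length of the side opposite to $x_i$. From \eqref{eq:PVM},
\[
\frac d{dt}\ell_3^2=c\,\mathcal A\,a_3(\ell_1^{-\nu}-\ell_2^{-\nu}),
\]
and cyclically, where $\mathcal A$ is the signed area and $c=c(\alpha)\neq0$. Given a nondegenerate scalene triangle $\xi$, we can thus choose nonzero intensities so that $\frac d{dt}\log\ell_i=1/\nu$ at $\xi$, for $i=1,2,3$. Then $F^0(\xi)-\xi/\nu$ is an infinitesimal rigid motion. After translating the triangle, $F^0(\xi)=(1/\nu+\ii\lambda)\xi$ for some real $\lambda$. By homogeneity, $t^{1/\nu+\ii\lambda}\xi$ solves \eqref{eq:PVM}.
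\end{remark}

\end{document}
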